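# The sharp waist inequality in positive curvature and for Hausdorff measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a closed Riemannian $n$-manifold with sectional curvature at least $1$, and let $f$ be a continuous map from $X$ to a metric space of dimension at most $k<n$. We show that some fibre of $f$ is, relative to the volume of $X$, at least as large as an equator $S^{n-k}\subset S^n$. This holds both for the volumes of all neighbourhoods and for Hausdorff measure. The first statement proves a conjecture of Gromov. The second was open even for maps $S^n\to\mathbb R^k$.

## 1. Introduction

Throughout, $X$ is a closed connected smooth Riemannian manifold of dimension $n\ge2$ with sectional curvature at least $1$. We write $\mu$ and $\sigma$ for the normalized volumes on $X$ and on the unit sphere $S^n$, and $F+r$ for the closed $r$-neighbourhood of $F$. The unit $m$-ball has volume $\omega_m$. The Hausdorff measure $\mathcal H^m$ is defined by the gauge $\omega_m(\operatorname{diam}/2)^m$.

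Gromov's waist theorem [G03, M11] says that every continuous map $S^n\to\mathbb R^k$ has a fibre $F$ with $\sigma(F+r)\ge\sigma(S^{n-k}+r)$ for all $r>0$. To our knowledge, the following three extensions have remained open.

1. **Positive curvature.** Gromov [G03] conjectured that the theorem holds with $X$ in place of $S^n$; see the statement in [M13, §2]. The case $k=1$ follows from the Lévy–Gromov inequality, and certain quotients of spheres are treated in [AHK]. For general $X$ and $k$, only the limiting case $r\to0$ was known, for sufficiently regular smooth maps. Its proof uses Almgren–Pitts theory and the Heintze–Karcher inequality [G10, M13].

2. **Hausdorff measure.** Gromov's filling method [G83] gives a fibre with $\mathcal H^{n-k}(F)\ge c_{n,k}\operatorname{vol}S^{n-k}$ for continuous maps $S^n\to\mathbb R^k$. Whether one can take $c_{n,k}=1$ is recorded as an open problem in [AHK, §1]. The sharp constant was known in special cases, such as generic smooth maps (Almgren; see [G83]) and odd maps [AHK].

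3. **Singular targets.** Karasev and Volovikov [KV] replaced $\mathbb R^k$ by any $k$-manifold. For polyhedral targets the sharp bound was unknown. For maps from $S^n$ to an $(n-1)$-polyhedron, [AHK, §2] obtains a fibre of length at least $\pi$, where $2\pi$ is expected.

We settle all three.

**Theorem 1.** *Let $1\le k<n$ and $m=n-k$. Let $f:X\to Y$ be a continuous map to a metric space of covering dimension at most $k$. Then there is a fibre $F=f^{-1}(y)$ such that*

$$\mu(F+r)\ge\sigma(S^m+r)\quad\text{for all }r>0,\tag{a}$$

$$\frac{\mathcal H^m(F)}{\operatorname{vol}X}\ge\frac{\operatorname{vol}S^m}{\operatorname{vol}S^n}.\tag{b}$$

**Corollary 2.** *With $k,m,Y$ as above, every continuous map from the Euclidean unit ball $B^n$ to $Y$ has a fibre whose lower Minkowski $m$-content and Hausdorff $m$-measure are both at least $\omega_m$.*

Linear maps show that these bounds are sharp. The endpoint $k=n$ of Gromov's conjecture is proved separately in Section 5.

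**Method.** Akopyan and Karasev [AK], following Klartag [K], found the Minkowski waist of the ball by a transport argument. They lift the map to a sphere of higher dimension through the Archimedes projection $S^{n+1}\to B^n$, which is $1$-Lipschitz and preserves normalized volume. They apply a waist theorem upstairs and push the large fibre down.

We use their argument for Corollary 2. The proof of Theorem 1 also involves a lift, through the *rolling map* $(S^{n-1})^N\to X$. It sends a sequence of directions to the endpoint of a broken geodesic with short steps. In the limit it carries the uniform measure to $\mu$, the equilibrium measure of Brownian motion. It need not be a contraction, but each step is given by an exponential map, which is a contraction near the origin.

Section 2 proves a waist theorem upstairs that can be used one step at a time, and deduces that some fibre contains the endpoint of an "$m$-dimensional diffusion" that has run for infinite time. Section 3 carries out the comparison of distances and measures infinitesimally and proves (a). Section 4 shows that such a diffusion cannot end in a set of small Hausdorff measure.

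Several ideas come from mean curvature flow: its representation by controlled martingales [ST] and by games [KS], differential inequalities for the distance function [AS], and Huisken's monotonicity formula [Hu]. We prove the versions we need.

## 2. A fibre that carries a diffusion

For a Euclidean space $V$, let $\mathcal A(V)$ be the compact convex set of symmetric operators $a$ with $0\le a\le I$ and $\operatorname{tr}a=m$. Put $\mathcal A_z=\mathcal A(T_zX)$.

### 2.1. A waist theorem for products of spheres

Let $S=\{v\in\mathbb R^n:|v|^2=m\}$. Call a finitely supported probability measure on $S$ *balanced* if $\mathbb Ev=0$ and $\mathbb E\,v\otimes v\in\mathcal A(\mathbb R^n)$. Let $K$ be a finite polyhedron of dimension at most $k$.

**Lemma 3.** *Let $G\subset S\times K$ be closed. Suppose that no slice $G_y=\{v:(v,y)\in G\}$ supports a balanced measure. Then there is a continuous map $v:K\to S$ with $v(y)\notin G_y$ for all $y$.*

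*Proof.* Fix $y$. The convex hull of $\{(v,v\otimes v):v\in G_y\}$ is compact and misses $\{0\}\times\mathcal A(\mathbb R^n)$. By separation there are a vector $q$ and a symmetric matrix $Q$, with eigenvalues $\alpha_1\ge\dots\ge\alpha_n$, such that

$$\langle q,v\rangle+\langle Qv,v\rangle>\max_{a\in\mathcal A(\mathbb R^n)}\operatorname{tr}(aQ)=\alpha_1+\dots+\alpha_m\qquad(v\in G_y).\tag{1}$$

Since $G$ is compact, the same pair works for nearby $y$. The right side is convex in $Q$, so the pairs that work for a given $y$ form a convex set. A Lipschitz partition of unity now gives Lipschitz functions $q(y),Q(y)$ satisfying (1). By compactness, (1) holds on $G$ with a uniform margin $\eta>0$.

Take $0<\delta<\eta/(2m)$, and let $L(y)$ be the positive part of the matrix $(\alpha_m(y)+\delta)I-Q(y)$. It is Lipschitz in $y$. At least $n-m+1=k+1$ of its eigenvalues are at least $\delta$.

We claim that for almost every $\xi\in\mathbb R^n$,
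$$L(y)(\xi-q(y))\ne0\quad\text{for all }y\in K.$$
Restrict $\xi$ to a fixed ball, and cover $K$ by $O(h^{-k})$ sets of diameter at most $h$. If the expression vanishes somewhere on a set containing $y_0$, then $|L(y_0)(\xi-q(y_0))|=O(h)$. This confines $\xi$ to a set of volume $O(h^{k+1})$. The total volume of exceptional $\xi$ is thus $O(h)$, which proves the claim.

Choose such a $\xi$ with $|\xi|\le\delta$, and put
$$v(y)=\sqrt m\,\frac{L(y)(\xi-q(y))}{|L(y)(\xi-q(y))|}.$$
Since $L\ge0$, we have $\langle q,v\rangle\le\langle\xi,v\rangle\le m\delta$. Since $v$ lies in the range of $L$, we have $\langle Qv,v\rangle\le m(\alpha_m+\delta)$. So the left side of (1) is at most $\alpha_1+\dots+\alpha_m+2m\delta$. Hence $v(y)\notin G_y$. ∎

**Proposition 4.** *Let $g:S^N\to K$ be continuous and null-homotopic, where $S^N$ is the $N$-fold product of $S$. Then there are $y\in K$ and a random point $(v_1,\dots,v_N)\in g^{-1}(y)$ such that each $v_j$ has a balanced conditional law given $v_1,\dots,v_{j-1}$.*

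*Proof.* Let $G_N\subset S^N\times K$ be the graph of $g$. Going downwards, define
$$G_{j-1}=\big\{(w,y)\in S^{j-1}\times K:\ \{v:(w,v,y)\in G_j\}\text{ supports a balanced measure}\big\}.$$
These sets are closed, because Carathéodory's theorem bounds the number of atoms needed. If some $y$ lies in $G_0$, we can choose $v_1,v_2,\dots$ successively, and we are done.

Suppose instead that $G_0$ is empty. Given a continuous $w:K\to S^{j-1}$ whose graph misses $G_{j-1}$, apply Lemma 3 to $\{(v,y):(w(y),v,y)\in G_j\}$. This extends $w$ to a map $K\to S^j$ whose graph misses $G_j$. After $N$ steps we have $w:K\to S^N$ with $g(w(y))\ne y$ for all $y$. But $g\circ w$ is null-homotopic, so it has Lefschetz number $1$ and must have a fixed point. ∎

### 2.2. Transport to $X$

An *$m$-diffusion* is a continuous adapted process $Z_s$ in $X$, together with a progressively measurable $a_s\in\mathcal A_{Z_s}$, such that
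$$\phi(Z_s)-\int^s\operatorname{tr}\big(a_u\nabla^2\phi(Z_u)\big)\,du$$
has martingale increments for every smooth $\phi$.

Fix an isometric embedding $X\subset\mathbb R^D$, and extend $a_s$ by zero on the normal space. Taking for $\phi$ the coordinates and their products gives

$$dZ=dM+b\,ds,\qquad d\langle M\rangle=2a\,ds,\qquad ab=0,\qquad |b|\le\beta.\tag{2}$$

Here $M$ is a martingale, $b$ is the trace of the second fundamental form against $a$, and $\beta$ depends only on the embedding.

**Proposition 5.** *There are a fibre $F$ of $f$ and an $m$-diffusion $(Z_s)_{-\infty<s\le0}$ with $Z_0\in F$ almost surely.*

*Proof.* We may assume that $Y=f(X)$ is compact. Mapping $Y$ to nerves of fine covers gives continuous maps $\pi_N:Y\to K_N$ to finite polyhedra of dimension at most $k$, with fibres of diameter at most $1/N$.

Fix $z_0\in X$ and an isometry $u_0:\mathbb R^n\to T_{z_0}X$. Let $h=N^{-1/2}$. Given $v_1,\dots,v_N$, put
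$$z_j=\exp_{z_{j-1}}\big(\sqrt{2h}\,u_{j-1}v_j\big),$$
and let $u_j$ be the parallel transport of $u_{j-1}$ along this step. The rolling map is $R_N(v_1,\dots,v_N)=z_N$. It is defined on all of $(\mathbb R^n)^N$, so its restriction to $S^N$ is null-homotopic.

Apply Proposition 4 to $\pi_N\circ f\circ R_N$. We obtain a random walk $(z_j)$ such that $f(z_N)$ lies in a deterministic set of diameter at most $1/N$. Along a subsequence these sets converge to a point $y\in Y$. By Taylor's formula,

$$\mathbb E[\phi(z_j)-\phi(z_{j-1})\mid v_1,\dots,v_{j-1}]=h\operatorname{tr}\big(a_j\nabla^2\phi(z_{j-1})\big)+O(h^{3/2}),\tag{3}$$

where $a_j\in\mathcal A_{z_{j-1}}$ is the conditional covariance of $u_{j-1}v_j$.

Place $z_j$ at time $(j-N)h$ and interpolate linearly in $\mathbb R^D$. This gives a process $Z^N$ on $[-\sqrt N,0]$. Let $\Gamma^N$ be the piecewise linear matrix process with $\Gamma^N_0=0$ and derivative $a_j$ during step $j$.

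The $\Gamma^N$ are uniformly Lipschitz. Each step of $Z^N$ is a martingale difference of size $O(\sqrt h)$ plus a term $O(h)$. Hence $\mathbb E|Z^N_t-Z^N_s|^4\le C|t-s|^2$ for $|t-s|\le1$. So a subsequence of $(Z^N,\Gamma^N)$ converges in law, for the topology of locally uniform convergence, to a pair $(Z,\Gamma)$ on $(-\infty,0]$. The process $Z$ lies in $X$, and $f(Z_0)=y$.

Use the filtration generated by the past of $Z$ and the past increments of $\Gamma$. The quotient $(\Gamma_t-\Gamma_s)/(t-s)$ lies in the closed convex hull of $\bigcup_{u\in[s,t]}\mathcal A_{Z_u}$. Therefore the left derivative $a_s$ of $\Gamma$ exists and belongs to $\mathcal A_{Z_s}$ for almost every $s$. At other times set $a_s=(m/n)I$ on $T_{Z_s}X$.

Finally, $\int_s^t\operatorname{tr}(\nabla^2\phi(Z)\,d\Gamma)$ is a bounded continuous function of $(Z,\Gamma)$ when $\Gamma$ has bounded Lipschitz constant. (Here $\phi$ and $\nabla^2\phi$ are extended smoothly off $X$.) The errors in (3) sum to $O(\sqrt h)$ on bounded time intervals. So the martingale property passes to the limit. ∎

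We prove Theorem 1 for this fibre $F$. Let $\Sigma\subset X\times[0,\infty)$ be the closure of the set of pairs $(z,t)$ such that $z$ lies in the support of the law of $Z_{-t}$. Put
$$F_t=\{z:(z,t)\in\Sigma\}.$$
Each $F_t$ is compact and nonempty. By continuity of paths, almost surely $(Z_{-t},t)\in\Sigma$ for all $t$.

Given $(z,t)\in\Sigma$, there are times $t_i\to t$ for which the event $|Z_{-t_i}-z|<1/i$ has positive probability. Conditioning on it gives an $m$-diffusion on $[-t_i,0]$ that starts within $1/i$ of $z$, stays in $\Sigma$, and ends in $F$. We call these processes the *restarts at $(z,t)$*. When $t=0$, their expected displacements tend to zero by (2). Thus $F_0\subset F$.

## 3. Neighbourhoods

**Lemma 6.** *Let $(z,t)\in\Sigma$ with $t>0$. Let $w$ be smooth near $(z,t)$, and suppose that $w|_\Sigma$ has a local minimum there. Then some $a\in\mathcal A_z$ satisfies*
$$a\nabla w=0\quad\text{and}\quad\partial_tw\le\operatorname{tr}(a\nabla^2w)\qquad\text{at }(z,t).$$

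*Proof.* Assume $w(z,t)=0$. We first find an $a$ satisfying the inequality alone. If there were none, we could choose $\eta>0$ and a compact neighbourhood $U\subset X\times(0,\infty)$ of $(z,t)$ with two properties: $w\ge0$ on $U\cap\Sigma$, and
$$\operatorname{tr}(a\nabla^2w)-\partial_tw\le-\eta\quad\text{at every }(z',t')\in U,\text{ for all }a\in\mathcal A_{z'}.$$
Let $\tau_i$ be the time taken by the $i$-th restart to leave $U$. Itô's formula for $w(Z_s,-s)$ shows that $\eta\,\mathbb E\tau_i$ is at most the expected initial value of $w$, which tends to zero. But the coefficients in (2) are bounded, so $\mathbb E\tau_i$ is bounded below. This is a contradiction.

The function $w-jw^2$ also has a local minimum on $\Sigma$ at $(z,t)$. Hence there is $a_j\in\mathcal A_z$ with
$$\partial_tw\le\operatorname{tr}(a_j\nabla^2w)-2j\langle a_j\nabla w,\nabla w\rangle.$$
Any limit point of the $a_j$ has both required properties. ∎

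Define
$$c(x,t)=\cos d(x,F_t).$$
By Myers' theorem $\operatorname{diam}X\le\pi$. So $c$ is upper semicontinuous, and it is $1$-Lipschitz in $x$. For each $t$ we have $|\nabla c|^2=1-c^2$ almost everywhere.

**Lemma 7.** *For every constant $\lambda\ge0$, in the sense of distributions on $X\times(0,\infty)$,*

$$\partial_tc\le\lambda^2(\Delta c+nc)-2m\lambda+mc.\tag{4}$$

*Proof.* By passing to the limit, it suffices to treat $\lambda>0$. We first prove (4) in the viscosity sense.

Let a smooth $\phi$ touch $c$ from above at $(x,t)$. Choose a nearest point $z\in F_t$ to $x$, and a unit-speed minimizing geodesic $\gamma:[0,\ell]\to X$ from $x$ to $z$. Then $\phi(\cdot,t)$ touches $\cos d(\cdot,z)$ from above at $x$. First variation and Hessian comparison give

$$\nabla\phi=\sin\ell\;\dot\gamma(0),\qquad\nabla^2\phi\ge-(\cos\ell)I.\tag{5}$$

Suppose that $0<\ell<\pi$. For small $v\in T_zX$, let $V$ be the parallel field along $\gamma$ with $V(\ell)=v$, and write $\bar v=V(0)$. Let $L(v)$ be the length of the curve
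$$s\mapsto\exp_{\gamma(s)}\big(g(s)V(s)\big),\qquad g(s)=\frac{\lambda\sin(\ell-s)+\sin s}{\sin\ell}.$$
The function $\psi(v)=\cos L(v)$ is smooth near $0$, and

$$\psi(v)\le\cos d\big(\exp_x(\lambda\bar v),\exp_zv\big),\quad\text{with equality at }v=0.\tag{6}$$

The first variation is $dL_0(v)=(1-\lambda)\langle v,\dot\gamma(\ell)\rangle$. For unit $v\perp\dot\gamma(\ell)$, the second variation formula and the curvature bound give
$$\nabla^2L_0(v,v)\le\int_0^\ell(g'^2-g^2)\,ds=\frac{(1+\lambda^2)\cos\ell-2\lambda}{\sin\ell}.$$
Hence, for $v\perp\dot\gamma(\ell)$,

$$\nabla^2\psi_0(v,v)\ge\big(2\lambda-(1+\lambda^2)\cos\ell\big)|v|^2.\tag{7}$$

If $\ell=0$, take $\bar v=v$ and $\psi(v)=\cos((1-\lambda)|v|)$. If $\ell=\pi$, then $X=S^n$ by the maximal diameter theorem; take $\bar v=v$ in $\mathbb R^{n+1}$ and $\psi(v)=-\cos((1+\lambda)|v|)$. In both cases (6) holds, and (7) holds for all $v$.

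Now define
$$w(\exp_zv,t')=\phi(\exp_x(\lambda\bar v),t')-\psi(v).$$
By (6), $w\ge0$ on $\Sigma$ near $(z,t)$, and $w(z,t)=0$. Let $a$ be given by Lemma 6. If $0<\ell<\pi$, then (5) and the first variation give $\nabla w=\sin\ell\;\dot\gamma(\ell)$, so $a\dot\gamma(\ell)=0$. Thus (7) applies on the range of $a$ in all cases.

Let $\bar a$ be $a$ transferred to $T_xX$. Since $\bar a\le I$ and $\nabla^2\phi+cI\ge0$, we have
$$\operatorname{tr}(\bar a\nabla^2\phi)\le\Delta\phi+nc-mc.$$
Therefore
$$\partial_t\phi\le\operatorname{tr}(a\nabla^2w)\le\lambda^2(\Delta\phi+nc-mc)-m\big(2\lambda-(1+\lambda^2)c\big),$$
which is (4) in the viscosity sense.

Equality in (4) is a linear heat equation with constant coefficients. By the maximum principle, $c(\cdot,t+h)$ is at most the solution at time $h$ with initial value $c(\cdot,t)$. Subtract $c(\cdot,t)$, divide by $h$, integrate against a nonnegative test function, and let $h\to0$. This gives (4) in distributions. ∎

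For an equator in $S^n$, equality holds in (4) when $\lambda=c$. This guides the choice of $\lambda$ below.

**Proposition 8.** *For all $t\ge0$ and $r>0$, we have $\mu(F_t+r)\ge\sigma(S^m+r)$.*

Since $F_0\subset F$, this proves part (a) of Theorem 1.

*Proof.* The argument is invariant under shifts of time, so we treat $t=0$.

*Smoothing.* Let $\chi_\varepsilon$ be a smooth probability density supported in $(0,\varepsilon)$, and put
$$c_\varepsilon(\cdot,t)=\int\chi_\varepsilon(s)\,e^{\varepsilon\Delta}c(\cdot,t+s)\,ds.$$
This smooth function satisfies $|c_\varepsilon|\le1$. It satisfies (4) at every point for every $\lambda\ge0$, so we may now let $\lambda$ depend on the point.

The choice $\lambda=0$ gives $\partial_tc_\varepsilon\le mc_\varepsilon$. A negative value would force $c_\varepsilon<-1$ at a later time, so $0\le c_\varepsilon\le1$. Upper semicontinuity gives $\limsup_{\varepsilon\to0}c_\varepsilon(x,0)\le c(x,0)$. Also $c_\varepsilon\to c$ in $L^2([0,T];H^1(X))$ for each $T$, and hence

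$$\int_0^T\!\!\int_X\big|1-c_\varepsilon^2-|\nabla c_\varepsilon|^2\big|\,d\mu\,dt\longrightarrow0.\tag{8}$$

*A one-dimensional equation.* Under $\sigma$, the density of $\cos d(\cdot,S^m)$ is proportional to
$$j(u)=u^m(1-u^2)^{k/2-1},\qquad0<u<1.$$
Fix a smooth nondecreasing $\Phi_0:[0,1]\to[0,1]$ that is constant near both endpoints. For small $\delta>0$, put $\lambda(u)=u+\delta$. Define a positive function $j_\delta$ on $[0,1)$ by

$$\big((1-u^2)j_\delta\big)'=\Big(\frac{2m}{\lambda}-\frac{mu}{\lambda^2}-nu\Big)j_\delta,\qquad j_\delta(\tfrac12)=j(\tfrac12).\tag{9}$$

The function $j$ solves (9) with $\delta=0$. Put
$$\mathcal L\Phi=\frac{\big((1-u^2)j_\delta\lambda^2\Phi'\big)'}{j_\delta}=(1-u^2)(\lambda^2\Phi')'-(n\lambda^2u-2m\lambda+mu)\Phi'.$$

Solve $\partial_t\Phi=\mathcal L\Phi$ on $[0,1-\delta]$ with Neumann conditions and initial value $\Phi_0$. This is a uniformly parabolic problem with a smooth solution. The maximum principle applied to $\Phi'$ gives $\Phi'\ge0$. As $t\to\infty$, the solution converges uniformly to
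$$\bar\Phi_\delta=\int_0^{1-\delta}\Phi_0\,j_\delta\Big/\int_0^{1-\delta}j_\delta.$$
At $u=1-\delta$ we have $\Phi'=0$ and $\Phi''\le0$, so $\partial_t\Phi\le0$ there. Extend $\Phi$ to $[1-\delta,1]$ as a constant in $u$. The extension is $C^{1,1}$ in $u$. With the convention $\Phi''=0$ on $[1-\delta,1]$, it satisfies $\partial_t\Phi\le\mathcal L\Phi$ on $[0,1]$.

*Comparison.* Use (4) for $c_\varepsilon$ with $\lambda=c_\varepsilon+\delta$, and integrate by parts:
$$\begin{aligned}
\frac d{dt}\int\Phi(c_\varepsilon,t)\,d\mu
&\le\int\Big(\partial_t\Phi+\Phi'\big[\lambda^2(\Delta c_\varepsilon+nc_\varepsilon)-2m\lambda+mc_\varepsilon\big]\Big)d\mu\\
&=\int\Big(\partial_t\Phi-\mathcal L\Phi+(\lambda^2\Phi')'\big(1-c_\varepsilon^2-|\nabla c_\varepsilon|^2\big)\Big)d\mu.
\end{aligned}$$
Integrate over $[0,T]$ and let $\varepsilon\to0$. By (8),
$$\min\Phi(\cdot,T)\le\int\Phi_0(c(x,0))\,d\mu(x).$$
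Letting $T\to\infty$ replaces the left side by $\bar\Phi_\delta$.

It remains to let $\delta\to0$. We have $j_\delta\to j$ pointwise on $(0,1)$, and
$$0\le\frac2\lambda-\frac u{\lambda^2}\le\frac1u.$$
By (9), $j_\delta$ is therefore uniformly bounded on $[0,\frac12]$, and $j_\delta\le j$ on $[\frac12,1)$. Dominated convergence gives
$$\int_{S^n}\Phi_0(\cos d(x,S^m))\,d\sigma\le\int_X\Phi_0(\cos d(x,F_0))\,d\mu.$$
For $0<r<\pi/2$, let $\Phi_0$ increase to the indicator of $(\cos r,1]$. The case $r\ge\pi/2$ follows by monotonicity, since $\sigma(S^m+r)\to1$ as $r\uparrow\pi/2$. ∎

## 4. Hausdorff measure

We may assume $\mathcal H^m(F)<\infty$. On subsets of $X$, the Hausdorff measures of the Riemannian metric and of the metric of $\mathbb R^D$ coincide. In Section 4.1, diameters and neighbourhoods are Euclidean. Put
$$\rho_\tau(x)=(4\pi\tau)^{-m/2}e^{-|x|^2/4\tau},\qquad x\in\mathbb R^D.$$

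### 4.1. The law of the endpoint

Let $(Z_s)_{0\le s\le T}$ be any $m$-diffusion with $Z_T\in F$ almost surely, and let $(\mathcal F_s)$ be its filtration. Put
$$\kappa=e^{\beta^2T/2},\qquad\theta(z)=\kappa\,\mathbb E\rho_T(Z_0-z).$$
The function $\theta$ is continuous. Our goal is the inequality of measures

$$\operatorname{Law}(Z_T)\le\theta\cdot\mathcal H^m|_F.\tag{10}$$

In this subsection, constants $C$ depend only on $m,\beta,T$.

Write $|x|_s^2=\langle(I-a_s)x,x\rangle$. Since $ab=0$, we have $|\langle b_s,x\rangle|\le\beta|x|_s$. Fix $z$ and $T'$, and set $x=Z_s-z$ and $\tau=T'-s>0$. By Itô's formula, the drift of $\rho_\tau(x)$ is $\rho_\tau(x)$ times
$$-\frac{|x|_s^2}{4\tau^2}-\frac{\langle b_s,x\rangle}{2\tau}\le-\frac{|x|_s^2}{8\tau^2}+\frac{\beta^2}2.$$
Therefore

$$\rho_{T'-s}(Z_s-z)\exp\Big(-\frac{\beta^2s}2+\int_0^s\frac{|Z_u-z|_u^2}{8(T'-u)^2}\,du\Big)\tag{11}$$

is a nonnegative supermartingale. This is our form of Huisken's formula. In particular,

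$$\mathbb E[\rho_\tau(Z_s-z)\mid\mathcal F_u]\le\kappa\,\rho_{\tau+s-u}(Z_u-z)\qquad(u\le s\le T,\ \tau>0).\tag{12}$$

We will also use the following elementary bound. If $z\in A$ and $\operatorname{diam}A\le r$, then

$$\mathbf 1_A\le Cr^m\rho_{r^2}(\cdot-z).\tag{13}$$

The next lemma says that, just before time $T$, the diffusion moves almost within a single $m$-plane. Define the nonnegative quantity
$$e(u)=\frac1{T-u}\int_u^T\operatorname{tr}\big((I-a_u)a_s\big)\,ds.$$

**Lemma 9.** *Almost surely, $\displaystyle\int_0^T\frac{e(u)}{T-u}\,du<\infty$.*

*Proof.* For $\delta\ge0$ put
$$J_\delta=\int_0^T\frac{|Z_T-Z_u|_u^2}{(T+\delta^2-u)^2}\,du.$$
Let $A\ni z$ be a closed set of diameter at most $r$, where $0<r\le\delta$. On the event $Z_T\in A$ we have $|Z_T-Z_u|_u^2\le2|Z_u-z|_u^2+2r^2$, and so
$$\frac{J_\delta}{16}\le\frac18+\int_0^T\frac{|Z_u-z|_u^2}{8(T+r^2-u)^2}\,du.$$
By (13), and by (11) with $T'=T+r^2$,
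$$\mathbb E\big[\mathbf 1_A(Z_T)\,e^{J_\delta/16}\big]\le Cr^m.$$
Summing over a nearly optimal cover of $F$ of mesh at most $\delta$ gives $\mathbb Ee^{J_\delta/16}\le C(\mathcal H^m(F)+1)$. By monotone convergence, $\mathbb EJ_0<\infty$.

By (2),
$$2(T-u)\,\mathbb Ee(u)=\mathbb E|M_T-M_u|_u^2\le2\,\mathbb E|Z_T-Z_u|_u^2+2\beta^2(T-u)^2.$$
Divide by $(T-u)^2$ and integrate. The integral in the lemma thus has finite expectation. ∎

For a compact convex set $A$, let $p_m(A)$ be the largest $m$-volume of an orthogonal projection of $A$ to an $m$-plane. If $\operatorname{diam}A\le r$ and $0<\varepsilon\le1$, the isodiametric inequality and Steiner's formula give

$$p_m(A)\le\omega_m(r/2)^m,\qquad p_m(A+\varepsilon r)\le p_m(A)+C\varepsilon r^m.\tag{14}$$

**Lemma 10.** *For each $0<\varepsilon<\frac12$ there are an event $\Omega_\varepsilon$ of probability at least $1-\varepsilon$ and a number $r_0>0$ with the following property. If $0<r\le r_0$ and $A\ni z$ is a compact convex set of diameter at most $r$, then*
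$$\mathbb P(Z_T\in A,\ \Omega_\varepsilon)\le\theta(z)\,p_m(A)+C\varepsilon r^m.$$

*Proof.* Let $\eta=\varepsilon^{2m+6}$ and $\tau_1=r^2/\varepsilon^2$. Fix $\tau\in[\tau_1,2\tau_1]$ and put $u=T-\tau$. We first show that, for $r$ small depending on $\varepsilon$,

$$\mathbb P\big(Z_T\in A,\ e(u)\le\eta\big)\le\theta(z)\,p_m(A)+C\varepsilon r^m.\tag{15}$$

Enlarging the probability space, write $dM=\sqrt{2a}\,dW$ for a Brownian motion $W$. Let $\Pi$ be an $\mathcal F_u$-measurable projection onto the span of $m$ top eigenvectors of $a_u$. The other eigenvalues are at most $m/(m+1)$, so $I-\Pi\le(m+1)(I-a_u)$. Since $\sqrt{a_s}\ge a_s$, we get, in the Hilbert–Schmidt norm,
$$\|\sqrt{a_s}-\Pi\|^2\le2\operatorname{tr}\big((I-\Pi)a_s\big)\le2(m+1)\operatorname{tr}\big((I-a_u)a_s\big).$$
Decompose $Z_T=G+E+\int_u^Tb_s\,ds$, where
$$G=Z_u+\sqrt2\,\Pi(W_T-W_u),\qquad E=\sqrt2\int_u^T(\sqrt{a_s}-\Pi)\,dW_s.$$
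The martingale defining $E$ has total quadratic variation at most $4(m+1)\tau e(u)$. For small $r$, the drift term has norm at most $\beta\tau\le\varepsilon r/2$. So $Z_T\in A$ implies that $G\in A+\varepsilon r$ or $|E|>\varepsilon r/2$.

*The first alternative.* Given $\mathcal F_u$, the point $G$ has density $\rho_\tau(\cdot-Z_u)$ on an affine $m$-plane. This plane meets $A+\varepsilon r$ in a set of volume at most $p_m(A+\varepsilon r)$. For $x\in A+\varepsilon r$ we have $|x-z|\le2r$, and hence
$$|z-Z_u|^2\le(1+\varepsilon)\big(|x-Z_u|^2+4r^2/\varepsilon\big).$$
As $r^2\le\varepsilon^2\tau$, it follows that $\rho_\tau(x-Z_u)\le(1+C\varepsilon)\rho_{(1+\varepsilon)\tau}(z-Z_u)$. By (12) and (14),
$$\mathbb P(G\in A+\varepsilon r)\le(1+C\varepsilon)\big(p_m(A)+C\varepsilon r^m\big)\,\kappa\,\mathbb E\rho_{T+\varepsilon\tau}(Z_0-z).$$
For small $r$ this is at most $\theta(z)p_m(A)+C\varepsilon r^m$, because $\rho_{T+\varepsilon\tau}\to\rho_T$ uniformly.

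*The second alternative.* Stop the martingale defining $E$ when its quadratic variation exceeds $4(m+1)\tau\eta$. Chebyshev's inequality gives
$$\mathbb P\big(|E|>\varepsilon r/2,\ e(u)\le\eta\mid\mathcal F_u\big)\le C\eta\varepsilon^{-4}.$$
Also, by (12) and (13),
$$\mathbb P(Z_T\in A\mid\mathcal F_u)\le Ce^{-|Z_u-z|^2/8\tau}.$$
The conditional probability that both events occur is at most the geometric mean of these bounds, which is
$$C\sqrt\eta\,\varepsilon^{-2}\tau^{m/2}\rho_{4\tau}(Z_u-z).$$
By (12), its expectation is at most $C\sqrt\eta\,\varepsilon^{-2-m}r^m=C\varepsilon r^m$. This proves (15).

*Averaging over $u$.* By Lemma 9, choose $\tau_0>0$ so that
$$\Omega_\varepsilon=\Big\{\int_{T-\tau_0}^T\frac{e(u)}{T-u}\,du\le\frac{\eta\varepsilon}2\Big\}$$
has probability at least $1-\varepsilon$. Take $r_0$ small enough that also $2\tau_1\le\tau_0$. On $\Omega_\varepsilon$, the inequality $e(u)\le\eta$ holds on at least a fraction $1-\varepsilon$ of the interval $[T-2\tau_1,T-\tau_1]$. Averaging (15) over this interval therefore bounds $(1-\varepsilon)\,\mathbb P(Z_T\in A,\Omega_\varepsilon)$. The factor $1-\varepsilon$ is absorbed in the error term. ∎

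Now let $H\subset F$ be a Borel set. Cover it by compact convex sets that meet $H$ and have diameters at most $r_i\le r_0$, with $\sum\omega_m(r_i/2)^m\le\mathcal H^m(H)+\varepsilon$. Sum Lemma 10 over the cover, use (14), and let $\varepsilon\to0$. This gives
$$\mathbb P(Z_T\in H)\le\sup_H\theta\cdot\mathcal H^m(H).$$
Since $\theta$ is continuous, (10) follows.

### 4.2. Proof of part (b)

By (10), part (b) is the case $\nu=\mathcal H^m|_F$ of the next statement.

**Proposition 11.** *Let $\nu$ be a finite measure on $F$. Suppose that $\operatorname{Law}(Z_T)\le\theta\nu$ for every $T>0$ and every $m$-diffusion on $[0,T]$ that ends in $F$, with $\theta$ as in Section 4.1. Then*
$$\frac{\nu(F)}{\operatorname{vol}X}\ge\frac{\operatorname{vol}S^m}{\operatorname{vol}S^n}.$$

*Proof.* Fix $t>0$ and $x\in X$, and let $z\in F_t$ be nearest to $x$. Take a weak limit point $\zeta$ of the endpoint laws of the restarts at $(z,t)$. By the hypothesis and (2), this probability measure satisfies
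$$\zeta\le e^{\beta^2t/2}\rho_t(\cdot-z)\,\nu,\qquad\Big|\int(x'-z)\,d\zeta(x')\Big|\le\beta t.$$
By Jensen's inequality,
$$\begin{aligned}
e^{\beta^2t/2}\int\rho_t(x'-x)\,d\nu(x')
&\ge\int\frac{\rho_t(x'-x)}{\rho_t(x'-z)}\,d\zeta(x')\\
&=\int\exp\Big(-\frac{|x-z|^2}{4t}+\frac{\langle x'-z,x-z\rangle}{2t}\Big)d\zeta(x')\\
&\ge g_t(|x-z|)\ \ge\ g_t\big(d(x,F_t)\big),
\end{aligned}$$
where $g_t(r)=\exp(-r^2/4t-\beta r/2)$ is decreasing. Integrate in $x$ and apply Proposition 8 to $F_t$:
$$e^{\beta^2t/2}\int_F\int_X\rho_t(x'-x)\,d\mu(x)\,d\nu(x')\ge\int_{S^n}g_t\big(d(x,S^m)\big)\,d\sigma(x).$$
As $t\to0$, the inner integral on the left is $(1+o(1))(4\pi t)^{k/2}/\operatorname{vol}X$, uniformly in $x'$. The right side is $(1+o(1))(4\pi t)^{k/2}\operatorname{vol}S^m/\operatorname{vol}S^n$. Dividing by $(4\pi t)^{k/2}$ gives the claim. ∎

This completes the proof of Theorem 1.

## 5. The ball and the case $k=n$

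**Proof of Corollary 2.** Let $P:S^{n+1}\subset\mathbb R^n\times\mathbb C\to B^n$ be the Archimedes projection. It is $1$-Lipschitz and sends volume to $2\pi$ times Lebesgue measure. Apply Sections 2–4 to $f\circ P$, with $(n+1,m+1)$ in place of $(n,m)$. This selects a fibre $\tilde F=P^{-1}(F)$.

As in [AK], we have $\operatorname{vol}(F+r)\ge\operatorname{vol}(\tilde F+r)/2\pi$. Since $\operatorname{vol}S^{m+1}=2\pi\omega_m$, part (a) gives the bound on the Minkowski content.

For the Hausdorff bound, assume $\mathcal H^m(F)<\infty$. If $A\subset B^n$ has diameter at most $r\le1$, then $P^{-1}(A)+r$ has volume $O(r^n)$. So $P^{-1}(A)$ is covered by $O(1/r)$ balls of radius $r$. Hence $\mathcal H^{m+1}(\tilde F)<\infty$, and Section 4.1 applies. The part of $\tilde F$ over $\partial B^n$ is $\mathcal H^{m+1}$-null, so by (10) the endpoint laws give it no mass.

On the rest, use the coordinates
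$$(x,\vartheta)\mapsto\big(x,h(x)e^{i\vartheta}\big),\qquad h(x)=\sqrt{1-|x|^2}.$$
We check the hypothesis of Proposition 11 for $\nu=\mathcal H^m|_{F\cap\operatorname{int}B^n}\otimes d\vartheta$.

Let $H\subset F$ be Borel and relatively compact in the open ball. Let $J$ be an arc, and fix $\Lambda\ge1$. Cover $H$ nearly optimally by small compact convex sets $A_i$ that meet $H$ and have diameters at most $r_i$. For each $i$, cut $J$ into arcs $J'$ with lengths between $\Lambda r_i$ and $2\Lambda r_i$.

The image of $A_i\times J'$ lies within $O_\Lambda(r_i^2)$ of a prism $\hat A+I$. Here, with $h$ evaluated at a point of $A_i$, the segment $I$ has length $h|J'|$. The base $\hat A$ is an affine image of $A_i$ under a map with singular values $1/h,1,\dots,1$. Hence
$$p_{m+1}(\hat A+I)\le h|J'|\,p_m(\hat A)+p_{m+1}(\hat A)\le|J'|\Big(\omega_m(r_i/2)^m+\frac{C_Hr_i^m}{\Lambda}\Big).$$
Apply Lemma 10 to the slightly thickened prisms. The sum of the $(m+1)$-st powers of their diameters stays bounded for fixed $\Lambda$. Let the mesh and $\varepsilon$ tend to zero, and then let $\Lambda\to\infty$. We obtain
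$$\mathbb P(Z_T\in H\times J)\le\sup_{H\times J}\theta\cdot\nu(H\times J).$$
These rectangles form a semiring generating the Borel sets, and $\theta$ is continuous. So $\operatorname{Law}(Z_T)\le\theta\nu$. Proposition 11 now gives
$$2\pi\,\mathcal H^m(F)\ge\nu(\tilde F)\ge\operatorname{vol}S^{m+1}=2\pi\omega_m.\qquad∎$$

**Proposition 12.** *Every continuous map $f:X\to\mathbb R^n$ has a fibre $F$ with $\mu(F+r)\ge\sigma(S^0+r)$ for all $r>0$.*

*Proof.* Hopf's theorem [Ho] states that, for a continuous map from a closed Riemannian $n$-manifold to $\mathbb R^n$ and any $\ell>0$, some geodesic of length $\ell$ has both endpoints in one fibre. Take such a geodesic $\gamma$ with $\ell=\pi$, and let $H=\{\gamma(0),\gamma(\pi)\}$.

For $x\in X$, the function $u(s)=\cos d(x,\gamma(s))$ satisfies $u''+u\ge0$ in distributions. Integrating against $\sin s$ gives $u(0)+u(\pi)\ge0$. Hence $H+\pi/2=X$.

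Let $V(r)$ be the volume of an $r$-ball in $S^n$. The Bishop–Gromov inequality, applied in the star-shaped Voronoi cells of $H$, shows that $\operatorname{vol}(H+r)/V(r)$ is nonincreasing. For $r\le\pi/2$ this gives
$$\mu(H+r)\ge V(r)/V(\pi/2)=\sigma(S^0+r).$$
For larger $r$, both sides equal $1$. ∎
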